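\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{itheorem}{Theorem}
\newtheorem{icorollary}[itheorem]{Corollary}
\newtheorem{idefinition}[itheorem]{Definition}
\newtheorem{inotation}[itheorem]{Notation}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\def\ord{\operatorname{ord}}
\def\ind{\operatorname{ind}}
\def\Gal{\operatorname{Gal}}
\def\covol{\operatorname{covol}}
\def\Im{\operatorname{Im}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\N{\mathbb{N}}
\def\F{\mathbb{F}}
\def\hh{\widehat{h}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Lcal}{\mathcal{L}}

\begin{document}
\title{Large prime factors of terms in elliptic divisibility sequences.}
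\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Erd\H{o}s conjectured, and Stewart proved, that the greatest prime factor of $2^{n}-1$ divided by $n$ tends to infinity. We prove the analog of this theorem for every elliptic divisibility sequence on an elliptic curve over $\Q$ with complex multiplication. For an arbitrary elliptic curve over $\Q$ we prove it outside a sparse set of indices. Both results come from an upper bound on elliptic Wieferich exponents, valid for all curves, which improves on Liouville's inequality. No conjecture and no isogeny is assumed.
\end{abstract}

\maketitle

\section{Introduction}

The Mersenne problem is the best known of several questions about the factorization of $2^{n}-1$. Another one concerns its greatest prime factor. By a theorem of Bang from 1886 this factor is at least $n+1$. In 1965 Erd\H{o}s \cite{Erdos} conjectured that its ratio to $n$ tends to infinity. This was proved by Stewart \cite{Stewart}, with the lower bound $n\exp (\log n/(104\log\log n))$. The question makes sense for other algebraic groups, and we study the following case.

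\begin{problem}\label{problem}
Let $P$ be a $\Q$-point of infinite order on an elliptic curve over $\Q$. Does the greatest prime factor of the denominator of $nP$, divided by $n$, tend to infinity with $n$?
\end{problem}

The elliptic counterpart of the Mersenne problem is the primality conjecture of \cite{EEW}, which predicts that these denominators are prime powers only finitely often. It is proved in \cite{EMS} for magnified points, such as the images of rational points under a nontrivial isogeny. Uniform and explicit versions are given in \cite{EIMS} and by Mah\'e in \cite{Mahe}. In those articles the isogeny splits the denominator into two factors, and diophantine approximation at the archimedean place shows that neither is trivial. This says nothing about the size of the primes that occur, since a denominator could be made of very high powers of a few small primes. Problem \ref{problem} asks us to exclude this.

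In this article we answer Problem \ref{problem} affirmatively for all curves with complex multiplication. For the other curves we answer it for almost all $n$.

\subsection{Background}

\begin{inotation}\label{notation-main}
Let $E$ be an elliptic curve given by a Weierstrass equation with coefficients in $\Z$, and let $P\in E(\Q )$ have infinite order. The elliptic divisibility sequence $(B_{n})_{n\ge 1}$ associated to $P$ is defined by
$$x(nP)=\frac{A_{n}}{B_{n}^{2}},\qquad B_{n}\ge 1,\quad \gcd (A_{n},B_{n})=1.$$
For a prime $p$ we denote by $n_{p}$ the least $n$ such that $p\mid B_{n}$, and we put
$$N_{p}:=v_{p}(B_{n_{p}}).$$
The canonical height is normalized by $\hh (Q)=\frac{1}{2}h(x(Q))+O(1)$.
\end{inotation}

\begin{idefinition}
The prime $p$ is a primitive divisor of $B_{n}$ if $n_{p}=n$. We call $N_{p}$ the Wieferich exponent of $P$ at $p$.
\end{idefinition}

Silverman \cite{Silverman-Wieferich} showed that $B_{n}$ has a primitive divisor when $n$ is large. At a prime of good reduction $n_{p}$ is the order of $P$ in $E(\F_{p})$, so Hasse's bound shows that such a divisor is at least $(\sqrt{n}-1)^{2}$. This is the analog of Bang's theorem, and we know of no better unconditional bound in the literature. Assuming the $abc$ conjecture, Akbary and Yazdani \cite{AY} obtain a prime factor $\gg n^{3-\epsilon}$ when $j(E)\in\{0,1728\}$. For the sequences $a^{n}-b^{n}$, a bound $n^{3/2-\epsilon}$ for almost all $n$ has recently been announced in \cite{almost-all}.

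The obstacle is the size of $N_{p}$. Liouville's inequality gives
\begin{equation}\label{trivial}
N_{p}\log p\ll n_{p}^{2}\ll p^{2},
\end{equation}
which allows a single prime of size about $n$ to account for all of $B_{n}$. Lower bounds for linear forms in $p$-adic elliptic logarithms are available (see \cite{RU,FP}), but to our knowledge none of them improves on (\ref{trivial}) in general as $p$ grows.

\subsection{Statement of the results}

Our first result is the elliptic analog of the conjecture of Erd\H{o}s.

\begin{itheorem}\label{theorem-CM}
We use notation \ref{notation-main} and we assume that $E$ has complex multiplication over $\overline{\Q}$. Let $0<\theta <1/5$. Then for every sufficiently large $n$ the term $B_{n}$ has a primitive prime divisor greater than
$$n\exp\left( (\log n)^{\theta}\right) .$$
\end{itheorem}

For a general curve we have to allow exceptions. They are rare enough to have density zero even among the prime indices.

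\begin{itheorem}\label{theorem-almost-all}
We use notation \ref{notation-main}. Let $0<\theta <1/6$. Then $B_{n}$ has a primitive prime divisor greater than $n\exp ((\log n)^{\theta})$ for all $n\le X$, with at most
$$O\left( X\exp\left( -(\log X)^{\theta}\right)\right)$$
exceptions.
\end{itheorem}

Both theorems follow from the next one, which corresponds to \cite[Theorem 2]{Stewart} and holds for every elliptic curve over $\Q$.

\begin{itheorem}\label{theorem-Wieferich}
We use notation \ref{notation-main}.
\begin{enumerate}
\item For every $A>0$ and every sufficiently large prime $p$ we have
$$N_{p}\le\frac{p^{2}}{(\log p)^{A}}.$$
\item There is a constant $p_{0}$, depending only on $E$ and $P$, such that
$$N_{p}\le p^{2}\exp\left( -\frac{(d^{-1}\log p)^{1/5}}{\log\log p}\right)$$
whenever $p>p_{0}$ is inert in the imaginary quadratic field of discriminant $-d$.
\end{enumerate}
\end{itheorem}

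It also has a consequence for all curves and all large indices, which applies in particular to prime power terms.

\begin{icorollary}\label{corollary-dichotomy}
We use notation \ref{notation-main}. Let $A>0$. For every sufficiently large $n$, either $B_{n}$ has a primitive prime divisor greater than $n(\log n)^{A}$, or it has more than $(\log n)^{A}$ primitive prime divisors. In particular, if $n$ is large and $B_{n}$ is a power of a prime $p$, then $p>n(\log n)^{A}$.
\end{icorollary}

We do not prove the primality conjecture, and we do not settle Problem \ref{problem} for every index when $E$ has no complex multiplication. What is missing in that case is a bound on the number of primes $p$ for which $\#E(\F_{p})$ takes a given value (see Remark \ref{remark-Kowalski}).

The guiding idea is due to Stewart. He inflates a linear form in one logarithm by inserting many small primes, and each of them gains a factor of about $\log p$ through the estimate of Yu \cite{Yu}. An earlier logarithmic saving is due to Yamada \cite{Yamada}. On an elliptic curve two difficulties arise.
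\begin{itemize}
\item The group $E(\Q )$ may have rank one, so there are no rational points to insert. We use algebraic points instead. They must be numerous, independent, of small height, and defined over a subfield of $\Q_{p}$ of small degree. In section \ref{section-Heegner} we obtain them from Heegner points for part (2) of Theorem \ref{theorem-Wieferich}, and from a theorem of Im and Larsen \cite{IL} for part (1).
\item We need an estimate in which each of $m$ points costs only a power of $m$. In bounds such as David's \cite{David} the cost per point is exponential in $m$. In section \ref{section-determinant} we prove a suitable estimate with an interpolation determinant in the sense of Laurent \cite{Laurent}. There is no extrapolation step. The zero estimate is replaced by an interpolation estimate for two cosets of a finite subgroup, proved in section \ref{section-interpolation}.
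\end{itemize}
The interpolation estimate is a weighted form of Nakamaye's argument on Seshadri constants of abelian varieties \cite{Nakamaye}, which builds on \cite{EKL}. Seshadri constants were applied to interpolation on algebraic groups by Fischler and Nakamaye \cite{FN}. Weighted jets are also combined with a determinant in a 2026 preprint of OpenAI on the irrationality exponent of $\pi$.

Section \ref{section-all} contains the proofs of Theorem \ref{theorem-almost-all} and Corollary \ref{corollary-dichotomy}. Section \ref{section-CM} treats curves with complex multiplication.

\section{Denominators and the formal group.}

Passing to a short Weierstrass equation changes $B_{n}$ only by powers of $2$ and $3$, so it does not affect our statements.

\begin{notation}\label{notation-short}
From now on $E$ is given by $y^{2}=x^{3}+a_{4}x+a_{6}$ with $a_{4},a_{6}\in\Z$, and $\Delta$ is the discriminant. The constants $c_{1},C_{1},C_{2},\dots$ are positive and depend only on $E$. Implied constants may depend on $E$ and $P$, and on $\theta$ or $A$ when these occur.

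We put $z=-x/y$. We denote by $Z(z)$ the point of the formal group with parameter $z$, and by $\oplus$ the formal group law, which has coefficients in $\Z$. For $k\ge 1$ let $E_{k}(\Q_{p})=Z(p^{k}\Z_{p})$.
\end{notation}

We recall from \cite[Chapters IV and VII]{aec} that $p^{k}\mid B_{n}$ if and only if $nP\in E_{k}(\Q_{p})$. For odd $p$ the formal logarithm identifies each $E_{k}(\Q_{p})$ with $p^{k}\Z_{p}$. For a short equation we have, at every prime,
\begin{equation}\label{valuation}
v_{p}(B_{n})=N_{p}+v_{p}(n/n_{p})\quad\textrm{if }n_{p}\mid n,
\end{equation}
and $v_{p}(B_{n})=0$ otherwise. If $p\nmid 6\Delta$ and $p\ge 7$, then $n_{p}\le\#E(\F_{p})\le 2p$.

\begin{lemma}\label{Liouville}
Let $L\subset\Q_{p}$ be a number field of degree $D$. Let $R\ne 0$ be a point of $E(L)$ lying in $E_{k}(\Q_{p})$. Then $k\log p\le D(\hh (R)+C_{1})$.
\end{lemma}
\begin{proof}
The place of $L$ induced by $\Q_{p}$ contributes at least $2k(\log p)/D$ to $h(x(R))$.
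\end{proof}

Taking $R=n_{p}P$ gives (\ref{trivial}). The next lemma is Silverman's \cite{Silverman-Wieferich}.

\begin{lemma}\label{primitive-part}
For all large $n$ we have $\displaystyle\sum_{p\,:\,n_{p}=n}N_{p}\log p\ge\frac{1}{2}n^{2}\hh (P)$.
\end{lemma}
\begin{proof}
Siegel's theorem \cite[Theorem IX.3.1]{aec} gives $\log B_{n}\sim n^{2}\hh (P)$. By (\ref{valuation}) the part of $B_{n}$ supported on nonprimitive primes divides $\prod_{\ell\mid n}\ell B_{n/\ell}$, where $\ell$ runs over primes. The logarithm of this product is at most $n^{2}\hh (P)\sum_{\ell}\ell^{-2}+O(\log n)$, and $\sum_{\ell}\ell^{-2}<1/2$.
\end{proof}

For a place $w$ of a number field $F$, let $|\cdot |_{w}$ extend a usual absolute value of $\Q$, and put $d_{w}=[F_{w}:\Q_{w}]/[F:\Q ]$.

\begin{lemma}\label{Taylor}
Let $Q\ne 0$ be a point of $E(F)$. There are real numbers $\rho_{w}(Q)\ge 1$ with
$$\sum_{w}d_{w}\log\rho_{w}(Q)\le\hh (Q)+C_{2}$$
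such that, for all $u,v,j\ge 0$, the coefficient of $z^{j}$ in $(x^{u}y^{v})(Q+Z(z))$ has $w$-adic absolute value at most $\rho_{w}(Q)^{2u+3v+j}$.

If $w$ is finite and $Q$ is $w$-integral, then $\rho_{w}(Q)=1$ and the series represents the function on the disc $|z|_{w}<1$.
\end{lemma}
\begin{proof}
Write $Z(z)=(U/z^{2},-U/z^{3})$, where $U\in 1+z\Z [[z]]$ converges near $0$ in $\C$. Put $X=x(Q)z^{2}$ and $Y=y(Q)z^{3}$. The slope $\lambda$ of the line through $Q$ and $Z(z)$ satisfies $z\lambda =-(U+Y)/(U-X)$, and
\begin{align*}
z^{2}x(Q+Z(z))&=(z\lambda )^{2}-X-U,\\
z^{3}y(Q+Z(z))&=z\lambda\left( X-z^{2}x(Q+Z(z))\right) -Y.
\end{align*}
These are fixed power series in $z,X,Y$ with integer coefficients, convergent near the origin of $\C^{3}$.

Let $r_{w}=\max\{ 1,|x(Q)|_{w}^{1/2},|y(Q)|_{w}^{1/3}\}$. If $w$ is finite, the coefficient of $z^{k}$ in any product of the two series is at most $r_{w}^{k}$, and we take $\rho_{w}=r_{w}$. If $w$ is archimedean, both series are bounded by a constant $C\ge 1$ on $|z|\le 1/(Cr_{w})$. Cauchy's inequality with $k=2u+3v+j\ge u+v$ shows that we can take $\rho_{w}=C^{2}r_{w}$. Finally the equation of $E$ gives $\sum_{w}d_{w}\log r_{w}\le\frac{1}{2}h(x(Q))+O(1)$.
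\end{proof}

\section{Interpolation on a power of an elliptic curve.}\label{section-interpolation}

In this section we work over $\C$.

\begin{notation}\label{notation-interpolation}
Let $m,S,T$ be positive integers. Let $\Lcal$ be the line bundle on $E^{m}$ given by the sum of the pullbacks of the origin under the $m$ projections. For an abelian subvariety $V\subset E^{m}$ of dimension $r$ we put $\chi (V)=(\Lcal^{r}\cdot V)/r!$. We put $\delta (V)=1$ if the first projection of $V$ is nonzero, and $\delta (V)=0$ otherwise. The weight of $\tau\in\N^{m}$ is
$$|\tau |_{T}:=\tau_{1}+\frac{\tau_{2}+\dots +\tau_{m}}{T}.$$
At a point of $E^{m}$ we use local coordinates $z_{1},\dots ,z_{m}$, where $z_{i}$ is a local parameter on the $i$-th factor.
\end{notation}

\begin{proposition}\label{interpolation}
We use notation \ref{notation-interpolation}. Let $G$ be a finite subgroup of $E^{m}$. Assume that every abelian subvariety $V$ of dimension $r\ge 1$ satisfies
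\begin{equation}\label{volume-condition}
S^{r}\chi (V)\ge 11^{r}\,T^{r-\delta (V)}\,\#(V\cap G).
\end{equation}
Let $\Sigma$ be the union of two distinct cosets of $G$. Then for every sufficiently large integer $a$, a global section of $\Lcal^{aS}$ can be found with arbitrarily prescribed Taylor coefficients of weight less than $a$ at all points of $\Sigma$.
\end{proposition}
\begin{proof}
For $\xi\in E^{m}$ let $\mathfrak{a}_{\xi}$ be the ideal $(z_{1},z_{2}^{T},\dots ,z_{m}^{T})$ at $\xi$. For a branch $b$ at $\xi$ of an irreducible curve $\mathcal{C}$, put
$$\nu (b)=\min\{\ord_{b}z_{1},\,T\ord_{b}z_{2},\dots ,T\ord_{b}z_{m}\} .$$
Let $\mu (\mathcal{C})$ be the sum of $\nu (b)$ over all branches of $\mathcal{C}$ at points of $G$. We first prove that
\begin{equation}\label{Seshadri}
S(\Lcal\cdot\mathcal{C})\ge 4\mu (\mathcal{C}).
\end{equation}

Assume that (\ref{Seshadri}) fails. After translating by a point of $G$ we have $0\in\mathcal{C}$. The sums $\mathcal{C}+\dots +\mathcal{C}$ are closed and irreducible, and their dimensions increase until they form a subgroup. So $\mathcal{C}$ generates an abelian subvariety $V$ of some dimension $r$, and every point of $V$ is a sum of $r$ points of $\mathcal{C}$.

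Choose linear coordinates $u_{1},\dots ,u_{r}$ on the tangent space of $V$, and transport them to every point of $V$ by the exponential map and translation. If $\delta (V)=1$, we take for $u_{1}$ the linear coordinate of the first factor and give it weight $1$. All other coordinates get weight $1/T$. Then a monomial of weight $\omega$ in the $u_{i}$ vanishes to order at least $\omega\nu (b)$ along each branch $b$ of a translate of $\mathcal{C}$ in $V$. The order of a section at a point of $V$ is defined as the least weight of a monomial in its Taylor expansion. It does not depend on the local trivialization.

We have $h^{0}(V,\Lcal^{aS})=(aS)^{r}\chi (V)$. The number of monomials of weight at most $4ra$ is asymptotic to $(4ra)^{r}T^{r-\delta (V)}/r!$, and $(4r)^{r}/r!<(4e)^{r}<11^{r}$. By (\ref{volume-condition}), for large $a$ there is a nonzero $f\in H^{0}(V,\Lcal^{aS})$ of order greater than $4ra$ at each point of $V\cap G$. For $\xi\in V$ let $\ind (\xi )$ be the least order of $f$ on $\xi +(V\cap G)$. We claim that
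\begin{equation}\label{index-drop}
\ind (\xi +c)\ge\ind (\xi )-4a\qquad (\xi\in V,\ c\in\mathcal{C}).
\end{equation}

Let $g\in V\cap G$ and $\mathcal{C}'=\xi +g+\mathcal{C}$. Let $\omega$ be the least order of $f$ at a point of $\mathcal{C}'$. Some derivative $\partial^{\sigma}f$ of weight $\omega$ is not identically zero on $\mathcal{C}'$, while all derivatives of smaller weight are. By the Leibniz rule, $\partial^{\sigma}f$ therefore defines a nonzero section of $\Lcal^{aS}$ on the normalization of $\mathcal{C}'$. It has $aS(\Lcal\cdot\mathcal{C})$ zeros, counted with multiplicity.

Each branch $b$ counted in $\mu (\mathcal{C})$ translates to a branch of $\mathcal{C}'$ at a point of $\xi +(V\cap G)$. Along that branch our section vanishes to order at least $(\ind (\xi )-\omega )\nu (b)$. Hence
$$(\ind (\xi )-\omega )\mu (\mathcal{C})\le aS(\Lcal\cdot\mathcal{C})<4a\mu (\mathcal{C}),$$
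so $\omega >\ind (\xi )-4a$. As $g$ is arbitrary, this proves (\ref{index-drop}). Applying it $r$ times, starting from $\ind (0)>4ra$, we find that $f$ vanishes at every point of $V$. This contradiction proves (\ref{Seshadri}). By translation the same inequality holds for any coset of $G$.

Now let $\mathfrak{a}$ be the ideal sheaf that equals $\mathfrak{a}_{\xi}$ at each $\xi\in\Sigma$ and is trivial elsewhere. Let $\pi :\widetilde{X}\to E^{m}$ be its blow-up, with exceptional Cartier divisor $\mathcal{F}$. The intersection of $\mathcal{F}$ with the strict transform of $\mathcal{C}$ is the sum of $\nu (b)$ over the branches at points of $\Sigma$. By (\ref{Seshadri}) it is at most $\frac{1}{2}S(\Lcal\cdot\mathcal{C})$. Since $-\mathcal{F}$ is relatively ample, it follows that $S\pi^{*}\Lcal -2\mathcal{F}$ is nef. Moreover $S\pi^{*}\Lcal -\epsilon\mathcal{F}$ is ample for small $\epsilon >0$. Hence $S\pi^{*}\Lcal -\mathcal{F}$ is ample.

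For large $a$ we have $\pi_{*}\Ocal (-a\mathcal{F})=\mathfrak{a}^{a}$ and the higher direct images vanish \cite[Lemma 5.4.24]{Lazarsfeld}. Serre's vanishing theorem then gives $H^{1}(E^{m},\Lcal^{aS}\otimes\mathfrak{a}^{a})=0$. So the global sections of $\Lcal^{aS}$ surject onto $\Lcal^{aS}\otimes\Ocal /\mathfrak{a}^{a}$. This is enough, because $\mathfrak{a}_{\xi}^{a}$ is generated by monomials of weight at least $a$.
\end{proof}

The next lemma reduces condition (\ref{volume-condition}) to the absence of short vectors in a lattice.

\begin{lemma}\label{lattice}
Let $n\ge 1$, and let $k_{1}=1,k_{2},\dots ,k_{m}$ be integers. Put
\begin{align*}
G&=\{ (k_{1}t,\dots ,k_{m}t):t\in E[n]\} ,\\
\Lambda &=\{\lambda\in\Z^{m}:\textstyle\sum_{i}\lambda_{i}k_{i}\equiv 0\bmod n\} .
\end{align*}
Let $\ell (\Lambda )$ be the least squared Euclidean length of a nonzero vector of $\Lambda$. Then every abelian subvariety $V$ of dimension $r$ satisfies
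$$\frac{\chi (V)}{\#(V\cap G)}\ge\frac{1}{n^{2}}\left(\frac{c_{1}\ell (\Lambda )}{m}\right)^{m-r}.$$
If $\delta (V)=0$, then $V\cap G=0$.
\end{lemma}
\begin{proof}
The last assertion holds because $k_{1}=1$. Write $E(\C )=\C /\Omega$, with $\Omega$ scaled to have covolume $1$. The class of $\Lcal$ is that of the standard K\"ahler form on $\C^{m}$, so $\chi (V)$ is the volume of $V$.

The preimage of $G$ in $\C^{m}$ is the lattice $\Omega_{G}=\Lambda^{*}\otimes\Omega$, where $\Lambda^{*}=\Z^{m}+\frac{1}{n}\Z (k_{1},\dots ,k_{m})$ is the dual of $\Lambda$. It has covolume $n^{-2}$, and its dual for the real scalar product is $\Omega_{G}^{*}=\Lambda\otimes\Omega^{*}$. If $W$ is the tangent space of $V$, the usual duality for primitive sublattices gives
$$\frac{\chi (V)}{\#(V\cap G)}=\covol (W\cap\Omega_{G})=n^{-2}\covol (W^{\perp}\cap\Omega_{G}^{*}).$$
Fix a basis $\omega_{1},\omega_{2}$ of $\Omega^{*}$. A nonzero vector $\lambda\omega_{1}+\lambda'\omega_{2}$ of $\Omega_{G}^{*}$ has squared length at least $2c_{1}(|\lambda |^{2}+|\lambda'|^{2})\ge 2c_{1}\ell (\Lambda )$, with $c_{1}$ depending only on $\Omega$.

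By Minkowski's theorem, a lattice of rank $s$ with minimal squared length $\ell$ has covolume at least $(\ell /s)^{s/2}$. We apply this to $W^{\perp}\cap\Omega_{G}^{*}$, which has rank $2(m-r)\le 2m$.
\end{proof}

\section{Wieferich exponents and auxiliary points.}\label{section-determinant}

We now show that each small point of $E$ whose reduction is a multiple of the reduction of $P$ improves the bound (\ref{trivial}) by a factor $\eta$.

\begin{proposition}\label{main-estimate}
Let $p\nmid 6\Delta$ be a prime and let $L\subset\Q_{p}$ be a number field of degree $D$. Let $Q_{1}=P,Q_{2},\dots ,Q_{m}$ be linearly independent points of $E(L)$ with canonical heights at most $H$, where $H\ge 1$. Assume that their reductions lie in the subgroup of $E(\F_{p})$ generated by the reduction of $P$. Let $\eta\ge 1$ satisfy
\begin{equation}\label{size-condition}
\log p\ge C_{3}\,m^{2}DH\eta ,
\end{equation}
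where $C_{3}$ is a sufficiently large constant. Then $N_{p}\le\lceil n_{p}^{2}\eta^{-m}\rceil$.
\end{proposition}
\begin{proof}
Put $n=n_{p}$, $T=\lceil n^{2}\eta^{-m}\rceil$ and $S=\lceil 11\eta T\rceil$. We assume that $N_{p}\ge T+1$ and derive a contradiction.

\medskip
\noindent\textbf{Step 1: a nearby torsion point.} Choose integers $k_{i}$, with $k_{1}=1$, such that $Q_{i}$ and $k_{i}P$ have the same reduction. Let $G$ and $\Lambda$ be as in Lemma \ref{lattice}.

We have $nP\in E_{T+1}(\Q_{p})$ and $v_{p}(n)\le 1$. Hence $nP=nR_{1}$ for some $R_{1}\in E_{T}(\Q_{p})$. The point $t=P-R_{1}$ is killed by $n$, and $R_{i}:=Q_{i}-k_{i}t$ lies in $E_{1}(\Q_{p})$. Write $R_{i}=Z(\zeta_{i})$, $\mathbf{Q}=(Q_{i})$ and $\mathbf{R}=(R_{i})$. Then
\begin{equation}\label{near-torsion}
\mathbf{Q}-\mathbf{R}\in G,\qquad v_{p}(\zeta_{1})\ge T,\qquad v_{p}(\zeta_{i})\ge 1\quad (i\ge 2).
\end{equation}

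\medskip
\noindent\textbf{Step 2: condition (\ref{volume-condition}) holds.} Let $\lambda\in\Lambda$ be nonzero. The point $\sum_{i}\lambda_{i}Q_{i}$ is nonzero, lies in $E_{1}(\Q_{p})$, and has height at most $m|\lambda |^{2}H$. Lemma \ref{Liouville} gives $\log p\le (1+C_{1})Dm|\lambda |^{2}H$. By (\ref{size-condition}) we therefore have $c_{1}\ell (\Lambda )/m\ge\eta$.

Let $V$ be an abelian subvariety of dimension $r\ge 1$. If $\delta (V)=1$, Lemma \ref{lattice} gives
$$\frac{S^{r}\chi (V)}{\#(V\cap G)}\ge (11\eta T)^{r}\frac{\eta^{m-r}}{n^{2}}=11^{r}T^{r}\frac{\eta^{m}}{n^{2}}\ge 11^{r}T^{r-1}.$$
If $\delta (V)=0$, then (\ref{volume-condition}) follows from $V\cap G=0$, $\chi (V)\ge 1$ and $S\ge 11T$.

\medskip
\noindent\textbf{Step 3: a nonzero determinant.} Let $o\in E(\overline{\Q})$ be a point whose order is a prime not dividing $np$, and put $\mathbf{o}=(o,\dots ,o)$. Consider the two distinct cosets
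$$\Sigma_{0}=\mathbf{o}+G,\qquad\Sigma_{1}=\mathbf{o}+\mathbf{Q}+G,$$
and let $F$ be a number field containing $L$ over which all their points are defined. Call a place of $F$ special if it lies above the place of $L$ induced by $\Q_{p}$. The weights $d_{w}$ of the special places add up to $1/D$.

Let $\xi =(\xi_{i})\in\Sigma_{0}\cup\Sigma_{1}$. At a special place $w$ the point $n\xi_{i}$ has the same reduction as $no$, and this reduction is nonzero. So $\xi_{i}$ is nonzero and $w$-integral. Also $\hh (\xi_{i})\le H$.

For a large integer $a$, the space $H^{0}(E^{m},\Lcal^{aS})$ has a basis consisting of monomials $f=\prod_{i}x_{i}^{u_{i}}y_{i}^{v_{i}}$ with $2u_{i}+3v_{i}\le aS$. Write
$$f(\xi_{1}+Z(z_{1}),\dots ,\xi_{m}+Z(z_{m}))=\sum_{\tau}f_{\tau}(\xi )z^{\tau}.$$
Form the matrix $(f_{\tau}(\xi ))$. Its rows are indexed by the monomials $f$, and its columns by the pairs $(\xi ,\tau )$ with $\xi\in\Sigma_{0}\cup\Sigma_{1}$ and $|\tau |_{T}<a$. Let $J$ be the number of columns, which is bounded by a polynomial in $a$. By Proposition \ref{interpolation} the matrix has rank $J$. Let $\mathcal{D}\in F^{\times}$ be a nonzero minor of size $J$.

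\medskip
\noindent\textbf{Step 4: upper bounds.} By Lemma \ref{Taylor}, at any place $w$ the entries in column $(\xi ,\tau )$ are bounded by $\prod_{i}\rho_{w}(\xi_{i})^{aS+\tau_{i}}$. Since $\sum_{i}\tau_{i}<aT$, we get
\begin{equation}\label{other-places}
\sum_{w\textrm{ not special}}d_{w}\log |\mathcal{D}|_{w}\le\log J!+Ja(mS+T)(H+C_{2}).
\end{equation}

Let $w$ be special, and embed $F$ in $\overline{\Q}_{p}$ accordingly, by an embedding that fixes $L$. This embedding preserves $G$, and all entries of the matrix become integral. For $\xi\in\Sigma_{1}$ the point $\xi'=\xi -\mathbf{R}$ belongs to $\Sigma_{0}$, by (\ref{near-torsion}). We have $\xi_{i}+Z(z_{i})=\xi_{i}'+Z(z_{i}\oplus\zeta_{i})$, so
$$f_{\tau}(\xi )=\sum_{\sigma\in\N^{m}}\kappa_{\tau\sigma}f_{\sigma}(\xi'),$$
where $\kappa_{\tau\sigma}$ is the coefficient of $z^{\tau}$ in $\prod_{i}(z_{i}\oplus\zeta_{i})^{\sigma_{i}}$. This coefficient does not depend on $f$. The formal group law has integer coefficients and no constant term, so
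$$v_{p}(\kappa_{\tau\sigma})\ge\sum_{i}\max\{ 0,\sigma_{i}-\tau_{i}\}\,v_{p}(\zeta_{i})\ge T\left( |\sigma |_{T}-|\tau |_{T}\right) .$$
From column $(\xi ,\tau )$ we subtract $\kappa_{\tau\sigma}$ times column $(\xi',\sigma )$, for all $\sigma$ of weight less than $a$. The remaining entries have valuation at least $T(a-|\tau |_{T})$. Doing this for the $J/2$ columns attached to $\Sigma_{1}$, we obtain
$$v_{p}(\mathcal{D})\ge T\sum_{\xi\in\Sigma_{1}}\ \sum_{|\tau |_{T}<a}(a-|\tau |_{T})=\frac{JaT}{2}\left(\frac{1}{m+1}+o(1)\right)$$
as $a\to\infty$. Here we have used that the mean of $1-\sum_{i}t_{i}$ on the standard $m$-simplex is $1/(m+1)$. Therefore
\begin{equation}\label{special-places}
\sum_{w\textrm{ special}}d_{w}\log |\mathcal{D}|_{w}\le -\frac{JaT\log p}{2D}\left(\frac{1}{m+1}+o(1)\right) .
\end{equation}

\medskip
\noindent\textbf{Step 5: conclusion.} We add (\ref{other-places}) and (\ref{special-places}), apply the product formula, divide by $Ja$ and let $a$ tend to infinity. Since $\log J!=o(Ja)$, this gives
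$$T\log p\le 2(m+1)D(mS+T)(H+C_{2}).$$
But $mS+T\le 13m\eta T$, so $\log p\le 52(1+C_{2})m^{2}DH\eta$. This contradicts (\ref{size-condition}) when $C_{3}$ is large enough.
\end{proof}

The hypothesis on the reductions can be removed by the box principle.

\begin{corollary}\label{working-form}
Let $p\nmid 6\Delta$ and let $L\subset\Q_{p}$ be a number field of degree $D$. Let $m,b,\beta$ be positive integers with $(\beta +1)^{b}>\#E(\F_{p})/n_{p}$, and put $s=m+b$. Let $P,P_{1},\dots ,P_{s}$ be linearly independent points of $E(L)$ with canonical heights at most $H_{0}$, where $H_{0}\ge 1$. If $\eta\ge 1$ and
$$\log p\ge C_{3}\,m^{2}b^{2}\beta^{2}DH_{0}\eta ,$$
then $N_{p}\le n_{p}^{2}\eta^{-m}+1$.
\end{corollary}
\begin{proof}
Consider the relations among the images of $P_{1},\dots ,P_{s}$ in $E(\F_{p})/\langle P\rangle$. Call a relation small if it has at most $b$ nonzero coefficients, each of absolute value at most $\beta$. By the box principle every set of $b$ indices supports a nonzero small relation.

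A subspace of $\Q^{s}$ of dimension at most $s-b$ meets some coordinate subspace of dimension $b$ trivially. Hence the small relations span a space of dimension greater than $s-b=m$. Choose $m-1$ independent ones, and let $Q_{2},\dots ,Q_{m}$ be the corresponding combinations of the $P_{i}$. Proposition \ref{main-estimate} applies with $H=b^{2}\beta^{2}H_{0}$.
\end{proof}

\section{Independent points over subfields of $\Q_{p}$.}\label{section-Heegner}

\subsection{A fixed number of points at every prime.}

\begin{lemma}\label{supply-fixed}
For each $s$ there is a constant $C(s)$, depending also on $E$ and $P$, with the following property. For every prime $p>C(s)$ there are a number field $L\subset\Q_{p}$ of degree at most $C(s)$ and points $P_{1},\dots ,P_{s}\in E(L)$ of height at most $C(s)$, such that $P,P_{1},\dots ,P_{s}$ are linearly independent.
\end{lemma}
\begin{proof}
Im and Larsen \cite{IL} proved that for every $\sigma\in\Gal (\overline{\Q}/\Q )$, the group of points of $E(\overline{\Q})$ fixed by $\sigma$ has infinite rank. So each $\sigma$ fixes an $s$-tuple of points that is independent together with $P$. The stabilizer of a tuple is open. By compactness there are finitely many such tuples, with every $\sigma$ fixing at least one of them.

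Let $F$ be a finite Galois extension of $\Q$ over which all these tuples are defined. If $p$ is unramified in $F$, take for $L$ the fixed field of the Frobenius element at a prime above $p$.
\end{proof}

\subsection{Many points at an inert prime.}

We use the following facts about the ring class field $K[f]$ of conductor $f$ of an imaginary quadratic field $K$ (see \cite[Sections 7, 9 and 11]{Cox} and \cite[Chapter 3]{Darmon}). Write $\Ocal_{K}=\Z +\Z\omega$ with $\Im\omega >0$. Let $M$ be a positive integer and let $q\nmid M$ be an odd prime.
\begin{itemize}
\item We have $K[f]=K(j(f\omega ))$. The point of $X_{0}(M)$ represented by $f\omega$ is defined over $K[Mf]$.
\item The field $K[f]$ is Galois over $\Q$, and $K[f]/K$ is unramified outside $f$. Every automorphism of $K[f]$ that is nontrivial on $K$ has order $2$ and acts on $\Gal (K[f]/K)$ by inversion.
\item For $k\ge 1$, restriction is an isomorphism from $\Gal (K[Mq^{k}]/K[Mq])$ onto $\Gal (K[q^{k}]/K[q])$. Both groups are identified with
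$$(\Z_{q}+q\Ocal_{K}\otimes\Z_{q})^{\times}/(\Z_{q}+q^{k}\Ocal_{K}\otimes\Z_{q})^{\times},$$
which is cyclic of order $q^{k-1}$.
\end{itemize}
That Heegner points of large conductor have infinite order is well known (see \cite{NS,Darmon}). We need a version that is uniform in $K$ and controls the rank.

\begin{proposition}\label{supply-Heegner}
Let $s\ge 1$, and let $p>C_{4}$ be inert in the imaginary quadratic field $K$ of discriminant $-d$. Then there are a number field $L\subset\Q_{p}$ and points $P_{1},\dots ,P_{s}\in E(L)$ such that $P,P_{1},\dots ,P_{s}$ are linearly independent and
$$[L:\Q ]\ll s\sqrt{d}\log d,\qquad\hh (P_{i})\ll\sqrt{d}+\log s.$$
\end{proposition}
\begin{proof}
Let $M$ be the conductor of $E$, and fix an odd prime $q\nmid M$. By the modularity theorem \cite{BCDT} there is a nonconstant map $\Phi :X_{0}(M)\to E$ over $\Q$ that sends the cusp $\infty$ to $0$. In a complex uniformization of $E$ it is given by
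\begin{equation}\label{q-expansion}
\Phi (\tau )=c\,e^{2\pi i\tau}\left( 1+O(e^{-2\pi\Im\tau})\right)\qquad (\Im\tau\ge 1),
\end{equation}
with $c\ne 0$.

Let $k\ge 2$. Put $F_{k}=K[Mq^{k}]$, and let $X_{k}\in X_{0}(M)(F_{k})$ be the class of $q^{k}\omega$. Put $\Gamma =\Gal (F_{k}/F_{1})$, and let $\sigma$ generate its subgroup $\Gal (F_{k}/F_{k-1})$ of order $q$. The class number formula gives
\begin{equation}\label{degree}
[F_{k}:\Q ]\ll q^{k}\sqrt{d}\log d.
\end{equation}
We consider the point $Y=\sigma\Phi (X_{k})-\Phi (X_{k})$ of $E(F_{k})$.

\medskip
\noindent\textbf{Step 1: $Y$ has infinite order for $k\ge k_{0}$, where $k_{0}$ depends only on $E$.} The Hecke correspondence $T_{q}$ is defined over $\Q$. The divisor $T_{q}(X_{k-1})$ consists of $X_{k}$ and the classes of the points
$$\tau_{l}=\frac{q^{k-1}\omega +l}{q},\qquad 0\le l<q.$$
Since $\sigma$ fixes $X_{k-1}$, it preserves this divisor. It moves $j(q^{k}\omega )$, so it moves $X_{k}$. Hence $\sigma X_{k}$ is the class of some $\tau_{l}$.

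Now $\Im\tau_{l}=q^{k-2}\sqrt{d}/2$, and the imaginary part of $q^{k}\omega$ is $q^{2}$ times larger. By (\ref{q-expansion}), for large $k$ the point $Y$ is nonzero and its distance to the origin is $O(\exp (-\pi q^{k-2}\sqrt{d}))$.

A nonzero point of finite order $n$ is at distance $\gg 1/n$ from the origin. By Masser's theorem \cite{Masser}, the torsion subgroup of $E$ over a number field of degree $D$ has order $O(D\log 2D)$. In view of (\ref{degree}), the point $Y$ cannot be torsion once $k$ exceeds a constant independent of $d$.

\medskip
\noindent\textbf{Step 2: the rank.} We take for $k$ the least integer such that $k\ge k_{0}$ and $q^{k-1}\ge 3s$. Then $q^{k}\ll s$. If $C_{4}\ge Mq$, the prime $p$ is unramified in $F_{k}$. Let $\iota$ be the Frobenius element at a prime above $p$, and let $L$ be its fixed field. That prime embeds $L$ in $\Q_{p}$. Since $p$ is inert in $K$, the element $\iota$ has order $2$ and inverts $\Gamma$.

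Let $W\subset E(F_{k})\otimes\Q$ be the kernel of $1+\sigma +\dots +\sigma^{q-1}$. It contains $Y$, and it meets $E(\Q )\otimes\Q$ trivially. It is a vector space over the cyclotomic field
$$\mathcal{Z}=\Q [\Gamma ]/(1+\sigma +\dots +\sigma^{q-1})\simeq\Q (e^{2\pi i/q^{k-1}}),$$
and $\iota$ acts on it semilinearly with respect to complex conjugation. So $(1+\iota )\mathcal{Z}Y$ is a vector space over the maximal real subfield $\mathcal{Z}^{+}$.

This space is nonzero. Indeed, if $\iota Y=-Y$ and $\alpha\in\mathcal{Z}$ is nonzero and purely imaginary, then $(1+\iota )\alpha Y=2\alpha Y\ne 0$. Its dimension over $\Q$ is therefore at least $[\mathcal{Z}^{+}:\Q ]\ge q^{k-1}/3\ge s$. It is spanned by the points $(1+\iota )\gamma Y\in E(L)$ with $\gamma\in\Gamma$. We choose $P_{1},\dots ,P_{s}$ independent among these points. They lie in $W$, so they remain independent after adjoining $P$.

\medskip
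\noindent\textbf{Step 3: the heights.} Each $P_{i}$ is a signed sum of four conjugates of $\Phi (X_{k})$. As $\Phi$ and $j$ are nonconstant maps on the fixed curve $X_{0}(M)$, we get
$$\hh (P_{i})\le 16\hh (\Phi (X_{k}))\ll 1+h(j(q^{k}\omega )).$$
The number $j(\omega )$ is an algebraic integer. Its conjugates are values of $j$ at points of the standard fundamental domain with imaginary part at most $\sqrt{d}/2$. So $h(j(\omega ))\ll\sqrt{d}$.

An isogeny of degree $q^{k}$ changes the stable Faltings height $h_{F}$ by at most $\frac{1}{2}\log q^{k}$ \cite{Faltings}. Moreover $\max\{ 1,h_{F}\}$ and $\max\{ 1,h(j)\}$ agree up to absolute constant factors \cite{Silverman-heights}. Hence $h(j(q^{k}\omega ))\ll\sqrt{d}+\log s$. The bound on $[L:\Q ]$ is (\ref{degree}).
\end{proof}

\subsection{The proof of Theorem \ref{theorem-Wieferich}.}

Throughout, $p$ is large.

For part (1) we may assume that $A$ is a positive integer. If $n_{p}\le p(\log p)^{-A}$, the result follows from (\ref{trivial}). Otherwise $\#E(\F_{p})/n_{p}<2(\log p)^{A}$. We apply Corollary \ref{working-form} to the points of Lemma \ref{supply-fixed}, with
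$$m=3A+1,\quad b=4A+1,\quad\beta =\lfloor (\log p)^{1/4}\rfloor ,\quad\eta =(\log p)^{1/3}.$$
Its hypotheses hold, because $(\beta +1)^{b}>(\log p)^{A+1/4}$ and $\beta^{2}\eta\le (\log p)^{5/6}$, while $D$ and $H_{0}$ are bounded. We obtain $N_{p}\le 4p^{2}(\log p)^{-A-1/3}+1$, which proves (1).

For part (2) put $u=(d^{-1}\log p)^{1/5}/\log\log p$ and $m=\lceil u\rceil$. We show that $N_{p}\le p^{2}e^{-m}$. If $m=1$, or if $n_{p}\le pe^{-m}$, this follows from (\ref{trivial}). So we assume that $m\ge 2$ and $n_{p}>pe^{-m}$. Then
$$\frac{\#E(\F_{p})}{n_{p}}<2e^{m}<4^{m},\qquad dm^{5}\le\frac{32\log p}{(\log\log p)^{5}}.$$
We apply Corollary \ref{working-form} with $b=2m$, $\beta =1$ and $\eta =12$, using the $s=3m$ points of Proposition \ref{supply-Heegner}. Since $d$ and $m$ are at most $\log p$, we have
$$m^{2}b^{2}DH_{0}\ll m^{5}\sqrt{d}\,(\log d)(\sqrt{d}+\log m)\ll dm^{5}(\log\log p)^{2}\ll\frac{\log p}{(\log\log p)^{3}}.$$
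The hypothesis of the corollary therefore holds once $p$ exceeds a constant depending only on $E$ and $P$. We conclude that
$$N_{p}\le 4p^{2}12^{-m}+1\le p^{2}e^{-m}.\eqno\qed$$

\section{Prime factors for an arbitrary elliptic curve.}\label{section-all}

\subsection{The proof of Theorem \ref{theorem-almost-all}.}

Fix $\theta'$ with $\theta <\theta'<1/6$. For large $X$ put $y=(\log X)^{\theta}$, $Y=Xe^{y}$ and $\varpi =(\log X)^{1/6}$. We first show that
\begin{equation}\label{average}
\sum_{p\le Y}N_{p}\log p\ll Y^{3}\exp\left( -(\log X)^{\theta'}\right) .
\end{equation}
By (\ref{trivial}) the primes $p\le\sqrt{X}$ contribute $O(X^{3/2})$. Let $\mathcal{Q}$ be the set of primes $q\le\varpi$ with $q\equiv 3\bmod 4$. It has $\gg\varpi /\log\varpi$ elements.

Suppose that $p\in [\sqrt{X},Y]$ is inert in $\Q (\sqrt{-q})$ for some $q\in\mathcal{Q}$. Then part (2) of Theorem \ref{theorem-Wieferich} gives
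$$N_{p}\le Y^{2}\exp\left( -c\,\frac{(\log X)^{1/6}}{\log\log X}\right)$$
with an absolute constant $c>0$. These primes contribute an acceptable amount to (\ref{average}).

By quadratic reciprocity, every other prime $p\in [\sqrt{X},Y]$ is a square modulo each $q\in\mathcal{Q}$. The squares occupy at most two thirds of the classes modulo $q$, and $\prod_{q\in\mathcal{Q}}q\le 4^{\varpi}\le Y$. So there are at most $2Y(2/3)^{\#\mathcal{Q}}$ such primes. Each contributes $O(Y^{2})$ by (\ref{trivial}). This proves (\ref{average}).

Let $\mathcal{E}$ be the set of exceptional indices in $(Xe^{-y},X]$. For $n\in\mathcal{E}$ all primitive divisors of $B_{n}$ are at most $Y$, and each prime is primitive for only one index. Lemma \ref{primitive-part} and (\ref{average}) give
$$\#\mathcal{E}\cdot X^{2}e^{-2y}\ll X^{3}e^{3y}\exp\left( -(\log X)^{\theta'}\right) .$$
Hence $\#\mathcal{E}\ll Xe^{-y}$. There are at most $Xe^{-y}$ smaller indices.\qed

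\subsection{The proof of Corollary \ref{corollary-dichotomy}.}

Assume that $n$ is large, and that $B_{n}$ has at most $(\log n)^{A}$ primitive prime divisors, all of them at most $n(\log n)^{A}$. They are all at least $n/2$. Part (1) of Theorem \ref{theorem-Wieferich}, with exponent $3A+2$, gives
$$\sum_{p\,:\,n_{p}=n}N_{p}\log p\ll (\log n)^{A}\cdot\frac{n^{2}(\log n)^{2A}}{(\log n)^{3A+2}}\cdot\log n=\frac{n^{2}}{\log n}.$$
This contradicts Lemma \ref{primitive-part}.\qed

\begin{remark}\label{remark-Kowalski}
Let $\mathcal{M}(g)$ be the number of primes $p$ with $\#E(\F_{p})=g$. This function is studied by Kowalski \cite{Kowalski}. Hasse's bound gives $\mathcal{M}(g)\ll\sqrt{g}$.

Suppose that $\mathcal{M}(g)\ll (\log g)^{C}$ for some $C$. Then $B_{n}$ has $O((\log n)^{A+C})$ primitive prime divisors up to $n(\log n)^{A}$. Corollary \ref{corollary-dichotomy}, applied with exponent $A+C+1$, would then answer Problem \ref{problem} for $E$. We cannot prove such a bound for curves without complex multiplication.
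\end{remark}

\section{Elliptic curves with complex multiplication.}\label{section-CM}

In this section $E$ has complex multiplication by an order $\Ocal$ in the imaginary quadratic field $K$ of discriminant $-d$. The primitive divisors that split in $K$ may be numerous, but their Wieferich exponents are small. Those that are inert are few, and Theorem \ref{theorem-Wieferich} applies to them.

\begin{lemma}\label{split}
If $p\nmid 6\Delta$ splits in $K$, then $N_{p}\log p\ll p$.
\end{lemma}
\begin{proof}
Embed $K$ in $\Q_{p}$. The endomorphisms of $E$ are defined over $K$, so sending $\alpha$ to the reduction of $\alpha P$ is a homomorphism $\Ocal\to E(\F_{p})$. Its kernel has index $O(p)$. By Minkowski's theorem the kernel contains some $\alpha\ne 0$ with $|\alpha |^{2}\ll p$.

Since $E$ has good reduction, $\alpha$ acts on the formal group by a power series over $\Z_{p}$. Hence $n_{p}(\alpha P)=\alpha (n_{p}P)$ lies in $E_{N_{p}}(\Q_{p})$. We may assume that $N_{p}\ge 2$. As $\alpha P\in E_{1}(\Q_{p})$ and $v_{p}(n_{p})\le 1$, it follows that $\alpha P\in E_{N_{p}-1}(\Q_{p})$. The point $\alpha P$ is nonzero and has height $|\alpha |^{2}\hh (P)\ll p$. We conclude by Lemma \ref{Liouville} with $L=K$.
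\end{proof}

\subsection{The proof of Theorem \ref{theorem-CM}.}

Fix $\theta'$ with $\theta <\theta'<1/5$. Let $n$ be large, and put $y=(\log n)^{\theta}$ and $Y=ne^{y}$. Assume that every primitive prime divisor $p$ of $B_{n}$ is at most $Y$. For large $n$ these primes do not divide $6d\Delta$, and they satisfy $p\ge n/2$ and $n\mid\#E(\F_{p})$.

\medskip
\noindent\textbf{Split primes.} We have $\#E(\F_{p})=kn$ with $k\le 2Y/n$. By Hasse's bound each value of $k$ comes from $O(\sqrt{Y})$ primes. Lemma \ref{split} gives
$$\sum_{\substack{n_{p}=n\\ p\textrm{ split}}}N_{p}\log p\ll\frac{Y}{n}\cdot\sqrt{Y}\cdot Y=n^{3/2}e^{5y/2}=o(n^{2}).$$

\medskip
\noindent\textbf{Inert primes.} By Deuring's criterion these primes are supersingular, so $\#E(\F_{p})=p+1$. Thus $p\equiv -1\bmod n$, and there are at most $2e^{y}$ of them. The discriminant $-d$ is fixed, so part (2) of Theorem \ref{theorem-Wieferich} gives $N_{p}\log p\le Y^{2}\exp (-(\log n)^{\theta'})$ for large $n$. Hence
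$$\sum_{\substack{n_{p}=n\\ p\textrm{ inert}}}N_{p}\log p\le 2n^{2}\exp\left( 3y-(\log n)^{\theta'}\right) =o(n^{2}).$$

Together these two estimates contradict Lemma \ref{primitive-part}.\qed

\end{document}
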